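\documentclass[aps,pra,eqsecnum,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\tr}{\mathop{\rm tr}}

\begin{document}

\title{An Exponentially Reliable Dual-Rail Quantum Computer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The optical computer of Chuang and Yamamoto needs a gate between two
single photons. We show how to perform any such gate exactly, using
linear optics, photon counting and feed-forward, with a heralded failure
probability that is exponentially small in the number $n$ of ancilla
photons. For unencoded dual-rail qubits, the best previous constructions
have failure probability of order $1/n$, or unheralded error of order
$1/n^2$. The exponential law persists when the ancillas are unentangled
single photons. We also prove a converse, so that
$\Theta(\log(1/\epsilon))$ ancilla photons are necessary and sufficient
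for failure probability $\epsilon$. Feed-forward is essential: every
unambiguous Bell analyzer built from one fixed interferometer fails with
probability at least $1/(n+2)$, which shows that Grice's analyzers are
optimal.
\end{abstract}

\maketitle

\section{Introduction}

One of the earliest complete designs for a quantum computer is the
optical machine of Chuang and Yamamoto~\cite{CY}, which solves Deutsch's
problem~\cite{DJ}. It stores each qubit as one photon in a pair of modes,
so that a lost photon can be noticed. For a loss $\gamma$ in its logic
gate, rejecting the faulty runs lowers the error from about $\gamma/2$ to
about $\gamma^2/16$. Balancing the loss among the modes removes this
remainder~\cite{CLP}.

The weak point of the design is the gate itself, which requires a Kerr
medium in which one photon shifts the phase of another by $\pi$. Knill,
Laflamme and Milburn (KLM) showed that ancilla photons and photon
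counters can take the place of the medium~\cite{KLM}. With $n$ ancilla
photons, their gate announces a failure with probability
$1-n^2/(n+2)^2\approx4/n$, and their ancilla state is optimal within its
family~\cite{GM}. If unannounced errors are tolerated, the error can be
made of order $1/n^2$~\cite{Franson,Oshima}. For the related task of Bell
measurement, Grice's analyzers fail with probability $1/(n+2)$ when $n+2$
is a power of two~\cite{Grice}. Later analyzers use other ancillas, but
do not improve this scaling~\cite{EvL,Kumar}.

Exponentially small failure rates are known for qubits that are already
encoded in many photons~\cite{KLM,Lee,Reiss}. Likewise, a computation on
a \emph{known} input can be run deterministically on a suitable entangled
state~\cite{YR}. An unknown qubit carried by one photon, however, must
first be brought into the code or the entangled state, and this step has
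relied on the gates just described.

How reliably, then, can linear optics act on a bare photon? It cannot do
so perfectly~\cite{LCS}, but to our knowledge the dependence on $n$ has
remained open. Even for a Bell analyzer without feed-forward, Grice's
value was known to be optimal only for $n=0$~\cite{CL}, or for
interferometers that preserve polarization. The latter result is due to
Olivo and Grosshans, who also gave numerical evidence for general
interferometers~\cite{OG}.

In this article we show that the best failure probability is
$e^{-\Theta(n)}$, and that Grice's analyzers are optimal among all fixed
interferometers. The new element in the construction is to capture the
input photon in installments of geometrically increasing size. The
portion already captured is used to conceal the information that the next
installment would otherwise give away.

Several of our tools are borrowed. The Fourier interferometer is that of
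KLM, which was adapted to two rails in Ref.~\cite{SLD}. The linked
photons are those of Yoran and Reznik~\cite{YR}, and rest on Popescu's
teleportation method~\cite{Boschi}. Repeated weak tapping with
feed-forward appears, for the preparation of known states, as
``bleeding''~\cite{bleed}. Our bound for fixed interferometers is a
quantitative form of a criterion of van Loock and
L\"utkenhaus~\cite{vLL}. We are concerned with scaling, and claim neither
a practical device nor fault tolerance.

We first state the problem and the results, and then describe two
components. The machine is assembled in Section~IV, and its response to
loss is found in Section~V. Section~VI proves the two lower bounds.

\section{Bob's Problem}

In Deutsch's problem, Bob holds a function $f$ of $N$ bits that is either
constant or balanced, and Alice must learn which. She sends him $N+1$
qubits, and he applies $U_f\ket{x,y}=\ket{x,y\oplus f(x)}$. One such
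exchange, together with single-qubit operations, gives her the answer
with certainty~\cite{DJ,Cleve}. If the qubits are dual-rail photons,
Alice needs only beamsplitters, phase shifters and counters. The
difficulty lies with Bob, whose apparatus is to apply $U_f$ to whatever
state arrives.

We give Bob an ancilla state of at most $n$ photons in finitely many
modes, prepared independently of the input. He may apply a passive
interferometer, count the photons in some modes, choose the next
interferometer according to the result, and continue in this way for
finitely many rounds. He then accepts or rejects the record of counts. We
say that he performs $U$ with \emph{failure probability} $\epsilon$ if
every accepted record acts on the input as a multiple of $U$, and the
probability of rejection is $\epsilon$. Accepted runs thus contain no
error at all.

A \emph{Bell analyzer} is an apparatus of the same kind that either names
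the Bell state of two dual-rail qubits correctly or reports failure. Its
failure probability is averaged over the four Bell states. A
controlled-{\sc not} gate, followed by a beamsplitter and counters, is a
Bell analyzer with the same $n$ and $\epsilon$.

We shall prove four statements. In the first two, $r$ is any positive
integer.
\begin{itemize}
\item[(1)] A circuit on $q$ dual-rail qubits containing $G$ two-qubit
gates can be performed with
\begin{equation}
 n=q(7r+1)+G,\qquad \epsilon<\frac{2q}{3^{r+1}-3}.
 \label{main}
\end{equation}
\item[(2)] Any two-qubit gate can be performed with
$\epsilon\le3^{1-r}$ using $O(r)$ unentangled single photons.
\item[(3)] A Bell analyzer without feed-forward has
$\epsilon\ge1/(n+2)$.
\item[(4)] Every Bell analyzer, and hence every controlled-{\sc not}
gate, has $\epsilon\ge e^{-C(n+1)}$, where $C$ is an absolute constant.
\end{itemize}

\section{Components of the Computer}

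We need a way to count photons without learning where they came from, and
a small quantum memory that can respond to the count.

The first is the Fourier interferometer~\cite{KLM} on modes
$0,\dots,M$,
\begin{equation}
 a_l^\dagger\to\frac1{\sqrt{M+1}}\sum_{p=0}^M\omega^{lp}a_p^\dagger,
 \qquad \omega=e^{2\pi i/(M+1)}.
\end{equation}
Let one photon enter each of the modes $1,\dots,k$, and call
$\lambda(\mu)$ the amplitude for the output counts
$\mu=(\mu_0,\dots,\mu_M)$. For each $k$, the numbers $|\lambda(\mu)|^2$
sum to one. Lowering $l$ by one multiplies each $a_p^\dagger$ by
$\omega^{-p}$. Photons entering the modes $0,\dots,k-1$ therefore give
the amplitude
\begin{equation}
 \omega^{-\sum_p p\mu_p}\,\lambda(\mu).
 \label{shift}
\end{equation}
The two inputs differ only by a phase that is known from the counts.

The second component is a set of linked photons~\cite{YR}. One photon in
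$3^m$ modes carries $m$ three-level labels, or qutrits. An interferometer
with additional vacuum modes can apply any isometry to these
labels~\cite{Reck}. A \emph{link} is a maximally entangled state of two
labels that belong to different photons.

Suppose that a photon carries some data and $m$ links, and let $W$ be an
isometry from the data to $m$ qutrits. Apply $W$, and measure each
resulting qutrit together with one link in the qutrit Bell basis. All
these labels belong to one photon, so the measurement is deterministic.
It teleports the outputs of $W$ to the far ends of the links. The outcome
is uniformly random, and the required corrections are permutations and
phase shifts of modes. Thus, \emph{at the cost of one photon, we can
apply any isometry and deliver its outputs to the linked photons}. The
isometry may depend on all earlier counts.

We use this as follows. A \emph{unit} consists of a control photon and
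$M$ probe photons. Each probe has three modes and is linked to the
control photon. In a \emph{chain} of units, each control photon is also
linked to the next. A qutrit, which we call the \emph{register}, is
passed down the chain. At each unit we may apply any isometry from the
register to the register and $M$ fresh probes.

\section{The Machine}

The main task is to transfer one unknown dual-rail qubit into the
register. Its rails are the modes $x_b$, with $b=0,1$. We use a chain of
$r$ units, one for each stage of the transfer, and start the register in
$\ket0$.

Call the modes of the $m$th probe $p^0_m$, $p^1_m$ and $s_m$. For a pair
of nonnegative integers $j=(j_0,j_1)$ with $j_0+j_1\le M$, let $\ket j$
be the state in which the first $j_0$ probes are in their $p^0$ modes,
the last $j_1$ are in their $p^1$ modes, and the others are in their $s$
modes. Among these pairs, define a triangle and two edges,
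\begin{equation}
 {\cal T}=\{j:j_0+j_1<M\},\qquad {\cal E}_b=\{j:j_b=0\}.
\end{equation}
Each edge has $M+1$ points. The triangle has $T=g(M+1)$ points, where
$g=M/2$.

Let $e_0=(1,0)$ and $e_1=(0,1)$. The machine rests on the observation
that, for either $b$, the sets ${\cal T}+e_b$ and ${\cal E}_b$ partition
the same set of pairs. A photon from rail $b$ shifts a triangle of counts
by $e_b$, and is betrayed only by the edge that it leaves empty. We fill
that edge using the part of the photon captured earlier.

With register values taken modulo 3 and $\nu(j)=j_0+2j_1$, define
\begin{align}
 V\ket0&=\frac1{\sqrt T}\sum_{j\in{\cal T}}\ket j\ket{-\nu(j)},\\
 V\ket{b+1}&=\frac1{\sqrt{M+1}}\sum_{j\in{\cal E}_b}
   \ket j\ket{b+1-\nu(j)}.
\end{align}
This is an isometry, because for any fixed $j$ the three register values
are different. Stage $i$ consists of four steps.
\begin{itemize}
\item[(a)] Apply $V$, using the $i$th unit.
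\item[(b)] Reflect a fraction $\tau_i=g^i/(g^i+\dots+g^r)$ of the
intensity in each rail $x_b$ into a fresh mode $y_b$.
\item[(c)] Send $(y_0,p^0_1,\dots,p^0_M)$ through one Fourier
interferometer and $(y_1,p^1_M,\dots,p^1_1)$ through another. Count all
their outputs, and call the two totals $k=(k_0,k_1)$.
\item[(d)] Add $\nu(k)$ to the register, and count the photons in the
modes $s_m$ with $k_0<m\le M-k_1$.
\end{itemize}
We also keep two \emph{flag} modes $f_0$ and $f_1$, which are initially
empty. If $k_0\ge1$, the mode $s_{k_0}$ becomes the new $f_0$. If
$k_1\ge1$, the mode $s_{M+1-k_1}$ becomes the new $f_1$. We stop when
$k_0+k_1=M$, or after stage $r$. \emph{We accept if each of $k_0$ and
$k_1$ was nonzero in at least one stage.}

To follow the state, we define the ``free'' and ``caught'' states
\begin{equation}
 \ket{F_b}=\ket{x_b}\ket0,\qquad \ket{C_b}=\ket{f_b}\ket{b+1},
\end{equation}
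where the first ket gives the position of a single photon and the second
is the register. The input is a superposition of $\ket{F_0}$ and
$\ket{F_1}$. For each $b$, a count $k$ can arise in three ways.

First, the photon is free and is not reflected. Then $j=k\in{\cal T}$,
the register returns to $0$, and the state is again $\ket{F_b}$.

Second, the photon is free and is reflected. Then $j=k-e_b$, which lies
in $\cal T$ exactly when $k_b\ge1$. The register becomes $\nu(e_b)=b+1$.
One more probe remains in its $s$ mode than in the first case, and this
mode is the new $f_b$. The state is $\ket{C_b}$.

Third, the photon was already caught. Then $j=k\in{\cal E}_b$, so $k_b=0$
and $f_b$ is unchanged. The register returns to $b+1$, and the state is
again $\ket{C_b}$.

In all cases $k_0+k_1\le M$, each mode counted in step (d) holds one
photon, and every mode that we abandon is empty. By Eq.~(\ref{shift}),
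the detailed counts $\mu,\mu'$ of the two interferometers contribute a
common factor $\lambda(\mu)\lambda(\mu')$, apart from a known phase in
the second case. We remove that phase with a shifter on the new $f_b$.
Omitting the common factor, whose squared modulus sums to one for each
$k$, the stage acts as
\begin{align}
 \ket{F_b}&\to\sqrt{\frac{1-\tau_i}T}\,[k\in{\cal T}]\,\ket{F_b}
   +\sqrt{\frac{\tau_i}T}\,[k_b\ge1]\,\ket{C_b},\nonumber\\
 \ket{C_b}&\to\frac1{\sqrt{M+1}}\,[k_b=0]\,\ket{C_b}.
 \label{stage}
\end{align}
A bracket is one if its condition holds and zero otherwise.

Now fix a sequence of counts that stops at stage $t$. No free component
survives, since either the last $k$ is outside $\cal T$ or $\tau_t=1$. If
$k_b$ was always zero, then $\ket{F_b}$ is mapped to zero. Otherwise,
Eq.~(\ref{stage}) allows exactly one path from $\ket{F_b}$ to
$\ket{C_b}$: the photon is caught at the \emph{last} stage $i$ with
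$k_b\ge1$. Put $Z=g+g^2+\dots+g^r$. Our reflectivities satisfy
$\tau_i\prod_{l<i}(1-\tau_l)=g^i/Z$, so this path has a positive
amplitude whose square is
\begin{equation}
 \frac{g^i}Z\cdot\frac1{T^i}\cdot\frac1{(M+1)^{t-i}}
 =\frac1{Z(M+1)^t}.
 \label{amp}
\end{equation}
The stage $i$ has dropped out, and with it all dependence on $b$. Every
accepted record therefore takes $\alpha\ket{F_0}+\beta\ket{F_1}$ to a
multiple of $\alpha\ket{C_0}+\beta\ket{C_1}$.

To finish, we mix $f_0$ and $f_1$ on a 50/50 beamsplitter and count both
outputs. After a known sign correction, the register holds
$\alpha\ket1+\beta\ket2$. If $t<r$, the unused units simply pass the
register along. Their probes are set to a fixed state and counted.

The failure probability also follows from Eq.~(\ref{amp}). For the input
$\ket{F_b}$, the rejected sequences that can occur are those lying
entirely in ${\cal E}_{1-b}$, except for the sequence of $r$ zero counts.
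The weights $(M+1)^{-t}$ of all stopped sequences in ${\cal E}_{1-b}$ sum
to one, since they describe uniform draws from that edge. Hence
\begin{equation}
 \epsilon_{\rm transfer}=\frac{1-(M+1)^{-r}}{g+g^2+\dots+g^r}.
 \label{fail}
\end{equation}
Accepted records act as multiples of an isometry, so this value holds for
every input, including one entangled with other qubits. For $r=1$ it is
$2/(M+1)$, the familiar inverse law. Each further stage divides it by
roughly $g$ and costs only $M+1$ photons.

Bob's apparatus is now easily assembled. He transfers each of the $q$
qubits with its own chain. He uses one further photon for each two-qubit
gate and one for each output, linked along the wires of the circuit. By
Section~III, the circuit then runs deterministically. Single-qubit gates,
and work qubits that start and end in $\ket0$, are absorbed into the
isometries. Each result is delivered to two of the modes of an output
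photon. The total is $qr(M+1)+G+q$ photons. Taking $M=6$ gives $g=3$ and
$Z=(3^{r+1}-3)/2$, which proves statement~(1).

In particular, the Fredkin gate of Ref.~\cite{CY}, which acts there on
two dual-rail qubits, takes $14r+3$ photons. Table~\ref{tab} compares
this with earlier gates. With $q=N+1$ and a circuit for $U_f$, we obtain
a machine for the $N$-bit Deutsch problem that never gives a wrong
answer. It is inconclusive with probability at most $\epsilon$, using
$G+O(N\log(2N/\epsilon))$ ancilla photons.

\begin{table}[b]
\begin{ruledtabular}
\begin{tabular}{ccccc}
$r$&$n$&Eq.~(\ref{main})&KLM~\cite{KLM}&Ref.~\cite{Franson}\\ \hline
3&45&$5.2\times10^{-2}$&$8.2\times10^{-2}$&$5.4\times10^{-3}$\\
7&101&$6.1\times10^{-4}$&$3.8\times10^{-2}$&$1.1\times10^{-3}$\\
13&185&$8.4\times10^{-7}$&$2.1\times10^{-2}$&$3.2\times10^{-4}$\\
\end{tabular}
\end{ruledtabular}
\caption{Failure probability of a controlled sign flip with $n$ entangled
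ancilla photons ($n+1$ for KLM, who need an even number). The last column
is an unheralded average error, taken from the optimized large-$n$ value
of about $11/n^2$.}
\label{tab}
\end{table}

It remains to dispense with the entangled ancilla. One chain of $2r+1$
units suffices for any two-qubit gate. The two registers travel inward
from the ends, and the middle unit applies the gate and uses two of its
probes as outputs. We grow this chain by a biased random walk, as in
Refs.~\cite{YR,Nielsen}.

We need two known facts. A controlled sign flip between two modes, each
holding at most one photon, can be heralded with probability $1/16$ using
two single photons~\cite{KLM}. Also, one entangling gate together with
all single-qudit unitaries generates every unitary on finitely many
qudits exactly~\cite{Bry}. Consequently, any fixed unitary on the labels
of a fixed number of photons can be heralded with positive probability,
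using a fixed number of single photons.

We can thus prepare a segment of $\ell_0$ units with some probability
$p'>0$. We can also make a Bell measurement on the inward links of the
end units of two chains, with a probability $p>0$ that does not depend on
$\ell_0$. This measurement joins the chains by entanglement swapping and
uses up those two units.

In each attempt we try to prepare a segment and, if we succeed, try to
join it to our chain. A successful join adds $\ell_0-2$ units. After a
failed join we discard the segment and one end unit. The other links are
unharmed, since the state is a product over links. A chain of fewer than
two units is simply replaced by the segment, which is no worse than a
successful join.

Fix $\ell_0$ so that $p(\ell_0-2)>1$. The length then dominates a sum of
independent bounded steps with positive mean. By Hoeffding's inequality,
$O(r)$ attempts reach length $2r+1$, except with probability $3^{-r}$.
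Each attempt uses a fixed number of single photons. Adding the failure
probability $2/Z\le2\cdot3^{-r}$ of the gate proves statement~(2).

\section{Error Correction}

The machine keeps the loss detection of the dual-rail design. It contains
a definite number of photons, all of which are eventually counted by Bob
or by Alice. We reject any run in which the total is short.

Consider one two-qubit gate with a correctly prepared entangled ancilla,
followed by Alice's measurement. The gate has at most $2r+3$ rounds: two
for each stage, and one each for the flags, the gate photon and the
outputs. Suppose that there are no dark counts, and that in each round
every mode, whether in use or waiting, has transmission $e^{-\gamma}$.
This is the balanced loss of Ref.~\cite{CLP}.

If no photon is lost in a round, the state is multiplied by
$e^{-\gamma\hat n/2}$, where $\hat n$ is the total number of photons
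present. That number is fixed by the preceding counts, so the factor is a
scalar. Accepted runs therefore remain exact for every $\gamma$. There
are $14r+5$ photons including the inputs, so
\begin{equation}
 P_{\rm reject}\le2\cdot3^{-r}+\gamma\,(14r+5)(2r+3).
\end{equation}
For small $\gamma$, the choice $r=\lceil\log_3(1/\gamma)\rceil$ gives
\begin{equation}
 P_{\rm reject}=O\big(\gamma\log^2(1/\gamma)\big).
\end{equation}

Under the same acceptance rule, a KLM gate with just one lossy round is
rejected with probability at least $1-e^{-\gamma n}n^2/(n+2)^2$. This is
of order $\sqrt\gamma$ for the best $n$. A Kerr gate with balanced loss
is rejected with probability of order $\gamma$. Linear optics thus comes
within logarithmic factors of the Kerr medium.

\section{Limits of Linear Optics}

Let us now consider an arbitrary Bell analyzer. We may fix any random
choices it makes, and assume that it counts every mode, one at a time.
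Traced back through the interferometers, the mode counted at step $i$ is
a combination $c_i$ of the initial modes. It depends on the earlier
counts $k_1,\dots,k_{i-1}$. Along each complete record, the $c_i$ form an
orthonormal basis of modes.

Let $d_i$ be the squared norm of the projection of $c_i$ onto the rails
of the first qubit, and let $\vec v_i$ be the unit Bloch vector of that
projection (arbitrary if $d_i=0$). Along each complete record,
$\sum_id_i=2$.

A complete record $h$ corresponds to a positive operator $E_h$ on the two
qubits. If $h$ is conclusive, $E_h$ annihilates three Bell states and is
a multiple of the projector on the fourth. Hence
\begin{equation}
 \tr[E_h(\vec\sigma\otimes1)]=0\quad\text{for conclusive }h,
 \label{blind}
\end{equation}
while the traces of the inconclusive $E_h$ sum to $4\epsilon$. In other
words, the analyzer must count the first photon while learning almost
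nothing about its state.

\subsection{Fixed interferometers}

Without feed-forward, the $c_i$ do not depend on the record. The operator
$\sum_hk_iE_h$ is then $c_i^\dagger c_i$, averaged over the ancilla and
restricted to the two qubits. Terms that move a photon into or out of a
qubit's pair of rails do not contribute. Thus
\begin{equation}
 \sum_hk_iE_h=\frac{d_i}2\,(\vec v_i\cdot\vec\sigma)\otimes1
   +1\otimes Y_i
\end{equation}
for some operator $Y_i$ on the second qubit. Taking the trace against
$(\vec v_i\cdot\vec\sigma)\otimes1$ and using Eq.~(\ref{blind}), we find
\begin{equation}
 2d_i\le\sum_{h\ \rm inconclusive}k_i\tr E_h .
\end{equation}
Since $\sum_ik_i\le n+2$, summing over $i$ gives $4\le4\epsilon(n+2)$.
This is statement~(3). Grice's analyzers~\cite{Grice} attain it whenever
$n+2$ is a power of two.

\subsection{Feed-forward}

The idea for the general case is as follows. The ancilla photons cannot
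be present at all of many different scales of the accumulated coupling
$d_1+\dots+d_i$. At a scale where few of them are counted, the input
photon shows itself.

Make the second qubit maximally mixed and regard it as part of the
ancilla. Let $\ket A$ be a purification of this enlarged ancilla, with
the rails of the first qubit empty. It has at most $n+1$ photons. We
write $\langle\cdot\rangle$ for averages in $\ket A$. If
$a_\psi^\dagger$ creates the first qubit in the state $\psi$, with Bloch
vector $\vec\psi$, then $a_\psi\ket A=0$. Along each complete record,
\begin{equation}
 a_\psi=\sum_iu_ic_i,\qquad
 |u_i|^2=\frac{d_i}2(1+\vec v_i\cdot\vec\psi)\le d_i .
 \label{u}
\end{equation}

Extend the protocol arbitrarily to all records with at most $n+2$
photons. Let $\Pi_h$ be the projector in Fock space for a complete or
partial record $h$. Through these projectors, functions of the record
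become commuting operators. The mean of such a function $F$ for the input
$\psi$ is $P_\psi(F)=\langle a_\psi Fa_\psi^\dagger\rangle$. For real $F$
with $|F|\le1$, Eq.~(\ref{blind}) gives
\begin{align}
 P_\psi(F)-P_{\psi^\perp}(F)
 &=\tfrac12\sum_hF(h)\tr[E_h(\vec\psi\cdot\vec\sigma\otimes1)]
 \nonumber\\
 &\le2\epsilon .
 \label{leak}
\end{align}
We shall construct functions for which the left side is not too small.
Put $\eta=10^{-6}$, $\kappa=10^{-4}$ and $J=2(n+1)/\eta$.

\emph{A common schedule.} We may assume that the $d_i$ do not depend on
the record, that $d_i\le4^{-J}/(n+1)$, and that the partial sums
$D_i=d_1+\dots+d_i$ take each of the values $4^{-1},\dots,4^{-J}$. To
arrange this, choose a sufficiently fine grid in $[0,2]$ containing these
values and all the finitely many partial sums that occur on any record.
Split each counted mode on beamsplitters with vacuum, so that each piece
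advances the sum by one grid interval. Adding the counts of the pieces
recovers the original count. Finally, insert counts of vacuum modes until
all records have the same number of steps with $d_i=0$ at each grid
point.

\emph{A quiet scale.} Let $m_i=\langle k_i\rangle$. Summing a geometric
series, we have
\begin{equation}
 \sum_{j=1}^J\ \sum_{i:\,D_i\le4^{-j}}2^jm_i\sqrt{D_i}
 \le2\sum_im_i\le\eta J .
\end{equation}
There are therefore a scale $\Delta=4^{-j}\ge4^{-J}$ and a step $t$ with
$D_t=\Delta$ such that
\begin{equation}
 \sum_{i\le t}m_i\sqrt{D_i}\le\eta\sqrt\Delta .
 \label{quiet}
\end{equation}
From now on all sums over steps end at $t$, and terms with $d_i=0$ are
omitted wherever we divide by $\sqrt{D_i}$. Comparison with an integral
gives $\sum_id_i/\sqrt{D_i}\le2\sqrt\Delta$. By the Cauchy--Schwarz
inequality,
\begin{equation}
 \delta\equiv\sum_i\sqrt{d_im_i}\le\sqrt{2\eta\Delta}.
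 \label{delta}
\end{equation}

\emph{The test function.} Let $R_i$ be the indicator of the event
$\sum_{l\le i}k_l\sqrt{D_l}\le\kappa\sqrt\Delta$, with $R_0=1$. Then
$X_i=R_{i-1}-R_i$ indicates that this threshold is first crossed at step
$i$. By Eq.~(\ref{quiet}) and Markov's inequality,
\begin{equation}
 \langle1-R_t\rangle\le\eta/\kappa=0.01 .
 \label{markov}
\end{equation}
Define $F_\psi=\sum_iX_i\,\vec v_i\cdot\vec\psi$, so that
$|F_\psi|\le1-R_t$ and $F_{\psi^\perp}=-F_\psi$. Let $\psi$ run over the
six eigenstates of the Pauli operators. Equation~(\ref{leak}) gives
\begin{equation}
 \sum_\psi P_\psi(F_\psi)\le6\epsilon .
 \label{upper}
\end{equation}

\emph{The counted part of the input mode.} Put
$\hat c_i=\sum_h\Pi_hc_i(h)$, summed over records of length $i-1$. This
operator commutes with all functions of $k_1,\dots,k_{i-1}$, and acts as
an ordinary annihilation operator with $\hat c_i^\dagger\hat c_i=k_i$.
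For fixed $\psi$, define
\begin{equation}
 L_i=R_{i-1}u_i\hat c_i,\quad L=\sum_iL_i,\quad O_s=a_\psi-L_{\le s},
\end{equation}
where $L_{\le s}$ and $L_{>s}$ denote partial sums of the $L_i$.

Truncate each record at step $s$ or at its crossing, whichever comes
first. By induction on $s$, we have $O_s=\sum_h\Pi_ha_h$, where $h$ runs
over the truncated records and $a_h=a_\psi-\sum_{i\le|h|}u_ic_i$. The
mode $a_h$ is orthogonal to all the modes counted in $h$, and does not
depend on the last count in $h$. It follows that $O_s$ commutes with
$L_s^\dagger$. It also follows that $O\equiv O_t$ commutes with $F_\psi$,
and that $[O,O^\dagger]=1-w$, where $w=\sum_iR_{i-1}|u_i|^2\le\Delta$.

We need two norm estimates. Let $\phi$ be a unit vector with at most
$n+1$ photons. Since $k_i^{-1/2}\hat c_i^\dagger$ is an isometry, we can
write
\begin{equation}
 L_i^\dagger\phi=k_i^{1/2}\phi_i,\qquad\|\phi_i\|^2\le d_i .
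 \label{polar}
\end{equation}
On every complete record,
$\sum_iR_ik_i\sqrt{D_i}\le\kappa\sqrt\Delta$. Applying the
Cauchy--Schwarz inequality within each record and then summing over
records gives
\begin{equation}
 \Big\|\sum_iR_iL_i^\dagger\phi\Big\|^2
 \le\kappa\sqrt\Delta\sum_i\frac{\|\phi_i\|^2}{\sqrt{D_i}}
 \le2\kappa\Delta .
 \label{old}
\end{equation}
The $X_i$ are mutually orthogonal projectors, and $d_i\le\Delta/(n+1)$,
so
\begin{equation}
 \Big\|\sum_iX_iL_i^\dagger\phi\Big\|^2
 \le\sum_id_i\bra\phi k_i+1\ket\phi\le2\Delta .
 \label{new}
\end{equation}
Both estimates also hold for sums over any subset of the steps. Now
$L_i^\dagger=(R_i+X_i)L_i^\dagger$. Taking adjoints, on states of at most
$n+2$ photons we therefore have
\begin{equation}
 \|L_{>s}\|\le(\sqrt{2\kappa}+\sqrt2)\sqrt\Delta<1.43\sqrt\Delta .
 \label{norm}
\end{equation}

\emph{The signal.} Substitute $a_\psi=O+L$, use $O\ket A=-L\ket A$, and
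abbreviate $F_\psi$ to $F$. This gives the exact identity
\begin{align}
 P_\psi(F)={}&\langle F\rangle-\langle Fw\rangle
   +\langle L^\dagger FL\rangle\nonumber\\
  &+2\,{\rm Re}\,\langle FOL^\dagger\rangle
   +\langle LFL^\dagger\rangle .
 \label{five}
\end{align}
The first term cancels in the sum over $\psi$. The second has modulus at
most $0.01\Delta$, by Eq.~(\ref{markov}). The third has modulus at most
$\delta^2$, because $\|L_iA\|\le\sqrt{d_im_i}$ and hence
$\|L_{\le s}A\|\le\delta$ for every $s$.

For the fourth term, write $O=O_s-L_{>s}$ and move $O_s$ through
$L_s^\dagger$ to obtain
\begin{equation}
 OL^\dagger\ket A=-\sum_s\big(L_s^\dagger L_{\le s}
   +L_{>s}L_s^\dagger\big)\ket A .
\end{equation}
Since $\|L_sFA\|\le\sqrt{d_sm_s}$, we have
\begin{equation}
 |\langle FL_s^\dagger L_{\le s}\rangle|\le\delta\sqrt{d_sm_s}.
\end{equation}
Next, $L_{>s}$ commutes with $k_s$, and $\|k_s^{1/2}FA\|\le\sqrt{m_s}$.
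Equations~(\ref{polar}) and (\ref{norm}) then give
\begin{equation}
 |\langle FL_{>s}L_s^\dagger\rangle|\le1.43\sqrt\Delta\sqrt{d_sm_s}.
\end{equation}
By Eq.~(\ref{delta}), the third and fourth terms together have modulus at
most $3\delta^2+2.86\,\delta\sqrt\Delta<0.005\Delta$.

For the last term, let $\ket\zeta=\sum_iX_iL_i^\dagger\ket A$. By
Eqs.~(\ref{old}) and (\ref{new}), $\langle LFL^\dagger\rangle$ differs
from $\bra\zeta F\ket\zeta$ by at most
$(2\kappa+4\sqrt\kappa)\Delta<0.041\Delta$. The errors for each $\psi$
thus total less than $0.06\Delta$.

Finally, Eq.~(\ref{u}) gives
$\sum_\psi|u_i|^2\,\vec v_i\cdot\vec\psi=d_i$, so
\begin{equation}
 \sum_\psi\bra\zeta F_\psi\ket\zeta
 =\sum_id_i\,\|X_i\hat c_i^\dagger A\|^2 .
 \label{signal}
\end{equation}
If $D_i>\kappa^2\Delta$, a single photon at step $i$ is enough to exceed
the threshold. In that case
$X_i\hat c_i^\dagger\ket A=\hat c_i^\dagger R_{i-1}\ket A$, whose squared
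norm is at least $0.99$. The $d_i$ of these steps sum to at least
$(1-\kappa^2)\Delta$, so Eq.~(\ref{signal}) is at least $0.98\Delta$.
Comparing with Eq.~(\ref{upper}), we find
$6\epsilon\ge(0.98-0.36)\Delta$, and therefore
\begin{equation}
 \epsilon\ge\frac\Delta{10}\ge\frac1{10}\,4^{-2\times10^6(n+1)} .
\end{equation}
This proves statement~(4).

\section{Conclusion}

The Kerr medium of the Chuang--Yamamoto computer can be replaced by
linear optics at a cost of $\Theta(\log(1/\epsilon))$ ancilla photons for
failure probability $\epsilon$, with no error in the accepted runs and no
prior encoding of the qubits. The improvement over the $1/n$ law comes
from feed-forward. A Bell analyzer with a fixed interferometer needs at
least $1/\epsilon-2$ ancilla photons, however they are entangled.

The construction and the converse reflect the same mechanism. The
coupling of the input photon to the counters must begin at a very small
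value, and each increase by a fixed large factor must be paid for with
ancilla photons that hide the input.

The constants are far from settled. Our upper and lower bounds have very
different coefficients in the exponent, and we have not tried to optimize
the lower bound or the preparation from single photons. The hardware is
also large. As described, each control photon is measured in
$3^{2M+2}$ modes. Decomposing $V$ into two-qutrit gates reduces this to
$81$ modes per photon, but multiplies the photon number by a constant. A
matter register that emits the probes would be a natural alternative,
since it never has to absorb a photon. Finding the optimal exponent, and
the effects of unbalanced loss and imperfect interference, are the next
questions.

\end{document}
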